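\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{con}[prop]{Construction}
\theoremstyle{remark}
\newtheorem*{remintro}{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\sn}{\mathsf{s}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\ac}{\mathrm{ac}}

\begin{document}

\title[Curves of $p$-rank zero on log Calabi-Yau pairs]{Curves of $p$-rank zero on smooth log Calabi-Yau pairs and K3 surfaces}
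\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a rational surface with a smooth anticanonical curve $D$, or a K3 surface. In genus zero its maximal tangency, respectively reduced, Gromov-Witten invariants count a finite set of rational curves. We show that the higher genus invariants also count a finite set of curves, which appears after reduction modulo an ordinary prime $p$. For primitive data, the genus $h$ BPS number times $(p-1)\cdots(p^h-1)$ is a sum of non-negative intersection multiplicities over the curves whose normalization has $p$-rank zero and at most one point over $D$. No genericity is assumed and the curves may have arbitrary singularities. This gives an enumerative meaning in every genus to the Katz-Klemm-Vafa formula and to the leading terms of the $q$-refined unbounded walls of $(\PP^2,E)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
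\tableofcontents

\section*{Introduction}

Let $X$ be a del Pezzo surface and $D$ a smooth anticanonical curve. For $X$ of degree at least $3$, Gr\"afnitz \cite{Gra} showed that the unbounded walls of the Gross-Siebert wall structure of $(X,D)$ compute the genus zero invariants of maximal tangency with $D$. After $q$-refinement they compute the invariants of all genera $g$ with insertion $(-1)^g\lambda_g$. For a K3 surface the analogous invariants are given by the Katz-Klemm-Vafa formula \cite{KKV}, proved for primitive classes in \cite{MPT}.

In genus zero these invariants count something. In a primitive situation there are finitely many affine lines in $X\setminus D$, or rational curves on the K3 surface, and each contributes a positive integer \cite{Tak}\cite{CGKT}\cite{Bea}\cite{FGS}. Curves of genus $h>0$ instead move in families of dimension $h$, and over $\mathbb{C}$ no finite set of them is singled out. In this paper we find such a set in characteristic $p$ and prove that the higher genus invariants count it.

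\subsection*{The statement}

Let $R$ be a complete discrete valuation ring with fraction field $K$ of characteristic zero and algebraically closed residue field $k$ of characteristic $p>0$. Let $X$ be a smooth projective surface over $R$. Let $\beta\in\mathrm{Pic}(X)$ be a class represented on $X_k$ by an integral curve, of arithmetic genus $a$. We consider two cases.
\begin{enumerate}
\item $X_k$ is rational, $D\in|-K_X|$ is a smooth curve of genus one, $w=\beta\cdot D$ is positive, and $P\in D(R)$ satisfies $\OO_D(wP)\simeq\beta|_D$.
\item $X$ is a K3 surface, $D=\emptyset$ and $w=0$.
\end{enumerate}
Let $B\subset|\beta|$ be the scheme of curves $C$ with $C\cap D=wP$. Since $H^1(X_k,-\beta)=0$, it is $\AAA^a_R$ in the first case and $\PP^a_R$ in the second. We call the data \emph{primitive} if all curves in $B_k$ are integral. We call them \emph{ordinary} if $D_k$, respectively $X_k$, is ordinary.

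Let $\M_g$ be the moduli space of genus $g$ stable log maps to $(X_K,D_K)$ of class $\beta$ with a single contact point, mapping to $P$ \cite{Che}\cite{GS}. In the K3 case take stable maps and the reduced virtual class. The virtual dimension is $g$, and we put
\[ N^g=\int_{[\M_g]^{\vir}}(-1)^g\lambda_g . \]

Call an integral curve $C$ in $B_k$ \emph{$p$-acyclic} if its normalization $\tilde C$ has $p$-rank zero and at most one point over $D$. Equivalently, the normalization of $C\setminus D$ has $H^1_c(-,\FF_p)=0$. With $\FF_\ell$ for $\ell\neq p$ in place of $\FF_p$, this condition would describe $\AAA^1$ and $\PP^1$. Write
\[ \Pi_h=\prod_{i=1}^h(p^i-1),\qquad \sn_m=2\sin\frac{m\hbar}{2},\qquad \gamma_w=\frac{\sn_w}{w\hbar}\ \ (w>0),\qquad\gamma_0=1 . \]

\begin{thmintro}\label{thm:main}
Suppose the data are primitive and ordinary. Then $B_k$ contains only finitely many $p$-acyclic curves. Each of them carries integers $m_h(C)\geq0$, the intersection multiplicities of Definition \ref{defi:mult}, and
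\[ \sum_{g\geq0}N^g\hbar^{2g-2}=\gamma_w\sum_{h=0}^a(-1)^h\,n_h\,\sn_1^{2h-2},\qquad\text{where}\quad n_h=\frac{1}{\Pi_h}\sum_{C\ p\text{-acyclic}}m_h(C). \]
The multiplicity $m_h(C)$ is zero for $h<g(\tilde C)$ and positive for $h=g(\tilde C)$. If $C$ is nodal and smooth at $P$, it is zero for all other $h$.
\end{thmintro}

In the last case the curves of geometric genus $h=g(\tilde C)$ near $C$ form a smooth variety of dimension $h$, and $m_h(C)$ is the multiplicity with which their Hasse-Witt matrix meets the cone of nilpotent matrices. The formula in fact holds curve by curve (Proposition \ref{prop:local}). There is no restriction on $p$.

Where the left hand side is known, we obtain closed formulas. Put $z=q-2+q^{-1}$. Let $M_d$ be the moduli space of stable one-dimensional sheaves on $\PP^2_{\mathbb{C}}$ of degree $d$ and Euler characteristic $1$.

\begin{thmintro}\label{thm:plane}
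Let $E\subset\PP^2_k$ be an ordinary smooth cubic and let $P\in E$ be a point such that $\OO_E(3P)\otimes\OO(-1)$ has order $d$. The $p$-acyclic curves of degree $d$ meeting $E$ only at $P$ satisfy
\[ \sum_{C}\sum_h\frac{m_h(C)}{\Pi_h}z^h=\frac{q^{1/2}-q^{-1/2}}{q^{3d/2}-q^{-3d/2}}\sum_j b_{2j}(M_d)\,q^{j-(d^2+1)/2}. \]
\end{thmintro}

Up to an explicit factor, this polynomial is the coefficient of $x^{3d}$ in $\log f_{\mathfrak p}(q)$ for an unbounded wall $\mathfrak p$ of order $d$ in the $q$-refined wall structure of \cite{Gra}, \S7.

\begin{thmintro}\label{thm:K3}
Let $X$ be an ordinary K3 surface over $k$ and let $\beta$ be an ample class with $\beta^2=2a-2$ such that all curves in $|\beta|$ are integral. Then only finitely many $C\in|\beta|$ have a normalization of $p$-rank zero, and $\sum_C\sum_h m_h(C)z^h/\Pi_h$ is the coefficient of $x^a$ in
\[ \prod_{n\geq1}\frac{1}{(1-x^n)^{20}(1-qx^n)^2(1-q^{-1}x^n)^2}. \]
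\end{thmintro}

For example, on an ordinary quartic surface with integral plane sections, the sections of $p$-rank zero are counted as follows:
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|}\hline
$h=0$ & $h=1$ & $h=2$ & $h=3$\\ \hline
$3200$ & $800(p-1)$ & $88(p-1)(p^2-1)$ & $4(p-1)(p^2-1)(p^3-1)$\\ \hline
\end{tabular}
\end{center}

\begin{remintro}
Theorem \ref{thm:main} fails for a supersingular cubic (\S\ref{S:calc}). We do not treat imprimitive data, where multiple covers and reducible curves contribute. We also do not prove that the multiplicities are $1$ for general data. For $h=0$ and $(\PP^2,E)$ this is a question about the singularities of the curves in \cite{Tak} that remains open, and the proof is arranged so as not to depend on it.
\end{remintro}

\subsection*{Motivation}

The higher genus invariants have well known interpretations in terms of sheaves. For $(\PP^2,E)$ this is due to Bousseau \cite{Bou3}, and for K3 surfaces it goes back to \cite{KKV}. See \cite{Zha1}\cite{Zha2} for recent results on the sheaf side for del Pezzo surfaces. These results identify BPS numbers with Betti numbers or Euler characteristics. They do not produce a finite set of curves of genus $h$.

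The reason to look in characteristic $p$ is a theorem of van der Geer \cite{vdG}: the locus of abelian varieties of $p$-rank zero has class $\Pi_g\lambda_g$. For $g=1$ this is Deuring's mass formula. Faber and van der Geer \cite{FvdG} determined the dimensions of the $p$-rank strata of the moduli space of curves. Cavalieri and Pries \cite{CP} used $\lambda_1$ to count non-ordinary curves in one-parameter families. These papers and the genus zero results above are the closest earlier work.

Two things are needed beyond van der Geer's formula. The first is finiteness, and this is where ordinarity enters. The second is control of the contribution of a badly singular curve, which we cannot expect to remove by moving $(X,D)$. We show that near any given curve the moduli space and its virtual class are pulled back from a family of blow ups of $\PP^2$ along the toric boundary, as in the tropical vertex \cite{GPS}. That family has enough parameters to make the general $p$-acyclic curve nodal. The proof of this adapts Tyomkin's tropical dimension bound \cite{Tyo}, with the $p$-rank in place of the genus. For the genus itself, nodality of the general plane curve in characteristic $p$ is proved in \cite{CHT}. The contribution of a nodal curve is then derived from the calculations in \cite{Pan}\cite{BP}\cite{Bou1}\cite{Bou2}.

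\subsection*{Plan of the paper}

In \S\ref{S:lambda} we localize $\lambda_g$ to curves of $p$-rank zero. In \S\ref{S:families} we apply this to stable maps of degree one onto a family of integral curves. In \S\ref{S:model} we construct the plane model and prove the dimension estimates. In \S\ref{S:formula} we compute the localized virtual class of the model. The theorems are proved in \S\ref{S:proof}, and \S\ref{S:calc} contains examples.

Chow groups have rational coefficients. We use intersection theory as in \cite{Ful}\cite{Vis}, including specialization from $K$ to $k$ (\cite{Ful}, \S20.3). Results over $\mathbb{C}$ are applied over $K$ by descending to a finitely generated subfield.

\section{Localizing the top lambda class}\label{S:lambda}

A connected nodal projective curve $\Sigma$ in characteristic $p$ has \emph{$p$-rank zero} if Frobenius is nilpotent on $H^1(\Sigma,\OO)$. This is a closed condition in families. It holds if and only if the dual graph is a tree and every component has $p$-rank zero.

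For a $k$-vector space $H$ of dimension $g$, let $N_g\subset\mathrm{Hom}(H^{(p)},H)$ be the reduced variety of nilpotent $p$-linear maps. The following is the linear algebra form of van der Geer's formula.

\begin{lem}\label{lem:cone}
The variety $N_g$ is irreducible of codimension $g$. Its $GL(H)$-equivariant class is $\Pi_g\,c_g(H^\vee)$.
\end{lem}

\begin{proof}
Consider pairs consisting of a complete flag $H=H_0\supset\ldots\supset H_g=0$ and a map $F$ with $F(H_{i-1})\subset H_i$. They form a vector bundle of rank $\binom g2$ over the flag variety, which maps onto $N_g$. This map is birational: where $F^{g-1}\neq0$, the inverse is given by $H_i=\mathrm{im}\,F^i$. This proves the first claim.

Put $x_i=c_1(H_{i-1}/H_i)$. The quotient of $\mathrm{Hom}(H^{(p)},H)$ by our bundle has Chern roots $x_i-px_j$ for $i\leq j$. The tangent bundle of the flag variety has roots $x_i-x_j$ for $i<j$. So the class of $N_g$ is
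\[ (1-p)^gx_1\cdots x_g\sum_{\sigma\in S_g}\sigma\Big(\prod_{i<j}\frac{x_i-px_j}{x_i-x_j}\Big)=x_1\cdots x_g\prod_{i=1}^g(1-p^i), \]
by \cite{Mac}, III, (1.4).
\end{proof}

\begin{con}
Let $H$ be a vector bundle of rank $g$ on a Deligne-Mumford stack $M$ over $k$, with a map $F:H^{(p)}\to H$. Let $M^{\nil}$ be the closed locus where $F$ is nilpotent. The cones $N_g$ form a closed substack of $\mathrm{Hom}(H^{(p)},H)$ that is flat over $M$. Pull back a cycle to this substack, apply the Gysin map of the section $F$, and divide by $\Pi_g$. This defines
\[ \lambda^{\loc}(H):A_*(M)\to A_{*-g}(M^{\nil}), \]
which commutes with proper pushforward, flat pullback and Gysin maps. For a family of nodal curves we always take $H=R^1\pi_*\OO$ with its Frobenius.
\end{con}

\begin{lem}\label{lem:loc}
\begin{enumerate}
\item The pushforward of $\lambda^{\loc}(H)\cap\alpha$ to $M$ is $c_g(H^\vee)\cap\alpha$.
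\item For an exact sequence $0\to H'\to H\to H''\to0$ of vector bundles compatible with $F$ we have $\lambda^{\loc}(H)=\lambda^{\loc}(H')\lambda^{\loc}(H'')$.
\item The locus $M^{\nil}$ has codimension at most $g$ everywhere. If $M$ is a smooth variety and the codimension is $g$, then $\Pi_g\lambda^{\loc}(H)\cap[M]$ contains each component of $M^{\nil}$ with a positive integer coefficient.
\end{enumerate}
\end{lem}

\begin{proof}
Lemma \ref{lem:cone} gives (1), and together with \cite{Ful}, Proposition 7.1, it gives (3). For (2) let $g',g''$ be the ranks. Inside the space of block triangular matrices, the nilpotent ones form the preimage of $N_{g'}\times N_{g''}$. This is irreducible of codimension $g$, so the Gysin pullback of $[N_g]$ is a multiple of it. Comparing equivariant classes for the parabolic subgroup shows that the multiple is $\Pi_g/\Pi_{g'}\Pi_{g''}$.
\end{proof}

\section{Stable maps of degree one}\label{S:families}

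\subsection{Marked curves}

\begin{defi}
A \emph{marked curve} $(C,Z)$ is an integral projective locally planar curve $C$ of arithmetic genus $a$ with an effective Cartier divisor $Z$ of degree $w$ supported at one point. For $w=0$ the divisor is empty. It is \emph{simple} if $C$ is nodal and smooth along $Z$. It is \emph{$p$-acyclic} if $\tilde C$ has $p$-rank zero and at most one point over $Z$.
\end{defi}

Let $(\mathcal C,\mathcal Z)$ be a flat projective family of marked curves over a smooth quasi-projective $R$-scheme $S$. Write $S^{\ac}\subset S_k$ for the $p$-acyclic locus. Stable maps $\mu:\Sigma\to C$ of genus $g$ and degree one to fibers of $\mathcal C$ form a proper stack over $S$ \cite{AO}. It is Deligne-Mumford, since the only non-contracted component maps birationally. We call this component the \emph{main component}. Let $\W_g(S)$ be the locus where $\mu^{-1}(Z)$ is connected or empty.

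\begin{lem}\label{lem:closed}
The locus $\W_g(S)$ is closed. The locus $\W_g(S)_k^{\nil}$ maps to $S^{\ac}$, and $S^{\ac}$ is closed.
\end{lem}

\begin{proof}
The condition is constructible, so consider a family over a discrete valuation ring. Connected components of $\mu^{-1}(Z)$ correspond to points of $C^+=\mathrm{Spec}\,\mu_*\OO_\Sigma$ over $Z$. The scheme $C^+$ is integral of dimension two. The preimage of $\mathcal Z$ in it is a Cartier divisor that is finite over the base, so all its components are horizontal. Hence the number of its geometric points cannot increase under specialization.

If $\Sigma$ has $p$-rank zero, then the main component is $\tilde C$ and each connected contracted subcurve meets it once. So $\mu^{-1}(Z)$ has as many connected components as $\tilde C$ has points over $Z$. Conversely the normalization of a $p$-acyclic curve lies in $\W_g(S)_k^{\nil}$ for some $g\leq a$. Thus $S^{\ac}$ is a finite union of proper images.
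\end{proof}

\begin{con}\label{con:Lambda}
Give $\mathcal C$ the rank one log structure defined by the Cartier divisor $\mathcal Z$. Let $\M_g(S)$ be the stack of stable log maps of genus $g$ and degree one to fibers of $\mathcal C_K\to S_K$, with one marking of contact order $w$. For $w=0$ take unmarked stable maps. This stack is proper over $S_K$ and its formation commutes with base change \cite{Che}\cite{GS}.

By the balancing condition, each connected component of $\mu^{-1}(Z)$ contains the marking. So there is a proper forgetful map $\M_g(S)\to\W_g(S)_K$. Push forward along it, specialize to $k$, apply $\lambda^{\loc}$, and push forward to $S^{\ac}$. This gives
\[ \Lambda_g:A_*(\M_g(S))\to A_{*-g}(S^{\ac}). \]
Each step commutes with the Gysin map $\phi^!$ of a morphism $\phi:S'\to S$ of smooth $R$-schemes. Hence so does $\Lambda_g$.
\end{con}

\subsection{Comparison with maps to a surface}

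\begin{lem}\label{lem:div}
Let $Y$ be a smooth surface over an Artinian local ring $A$ with algebraically closed residue field. Let $\nu:C\to Y_0$ be an unramified map from an integral projective curve to the closed fiber. Let $\mu:\Sigma_0\to C$ be a map of degree one from a connected nodal curve, and let $f:\Sigma\to Y$ be a deformation of $\nu\circ\mu$.
\begin{enumerate}
\item The map $f$ factors through a unique deformation $\nu_A:C_A\to Y$ of $\nu$.
\item Let $G\subset Y$ be a smooth divisor such that $\nu^{-1}(G)$ is a single point of length $w$. Suppose that $\Sigma$ is smooth and $f^*G=w\sigma$ for a section $\sigma$, or that $\QQ\subset A$ and $f$ underlies a log map to $(Y,G)$ with one marking $\sigma$ of contact order $w$. Then $\nu_A^{-1}(G)$ maps isomorphically onto the divisor $wf(\sigma)$ of $G$.
\end{enumerate}
\end{lem}

\begin{proof}
Both claims are local on $C$. So replace $Y$ by its henselization at $\nu(c)$ for a point $c\in C$, and replace $C$ and $\Sigma$ by their parts over $c$. Now $C$ is a divisor in $Y_0$.

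Away from the closed point, $f$ is a closed immersion onto a Cartier divisor. The line bundle of this divisor extends to $Y$ as $\det Rf_*\OO_\Sigma$ \cite{KM}. Its canonical section extends as well, since $Y$ has depth two. This defines $C_A$ and shows that it is unique. The equation of $C_A$ pulls back to a section of $f_*\OO_\Sigma$ supported at the closed point. The sheaf $f_*\OO_{\Sigma_0}$ has no nonzero such sections, because each connected component of the contracted locus meets the main component. By induction on the length of $A$ the same holds for $f_*\OO_\Sigma$. This proves (1).

For (2) choose coordinates $x,y$ with $G=\{y=0\}$, such that $C$ is finite over the $x$-axis and $f(\sigma)$ is the origin. Then $C_A\cap G$ is cut out on $G$ by the norm $\mathrm{Nm}(y)$. If $\Sigma$ is smooth, $f^*y$ is a unit times the $w$-th power of an equation of $\sigma$, so $\mathrm{Nm}(y)$ is a unit times $x^w$. For a log map, $d\log y$ pulls back to a section of $\omega_{\Sigma/A}(\sigma)$ with residue $w$. Its trace to the $x$-axis is $d\log\mathrm{Nm}(y)$, which therefore differs from $w\,d\log x$ by a regular form. In characteristic zero this gives the same conclusion.
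\end{proof}

All obstruction theories below are relative to the same stack $\mathfrak B$. This is the pure-dimensional stack of prestable log curves used in \cite{GS}, or the stack of prestable curves if $w=0$. Our moduli spaces are quotient Deligne-Mumford stacks over $K$ with quasi-projective coarse spaces. We write $T^{\vir}\in K^0$ for the class of the dual of a perfect obstruction theory.

\begin{lem}\label{lem:vir}
Let $\phi:S'\to S$ be a morphism of smooth $K$-varieties with trivial tangent bundles, let $\M\to S$ be a stack as above, and put $\M'=\M\times_SS'$. Suppose that $\M$ and $\M'$ carry perfect obstruction theories relative to $\mathfrak B$ with
\[ T^{\vir}_{\M'}=T^{\vir}_{\M}|_{\M'}+(\dim S'-\dim S)[\OO]-[\mathcal E] \]
for a vector bundle $\mathcal E$. Then $[\M']^{\vir}=e(\mathcal E)\cap\phi^![\M]^{\vir}$.
\end{lem}

\begin{proof}
By Jouanolou's trick, we may pull back to an affine bundle and assume that the coarse space of $\M$ is affine. This changes both obstruction theories by the same relative cotangent bundle and does not change Chow groups. Now vector bundles on $\M$ are projective objects, so the map from $\Omega_S$ to the cotangent complex lifts to the obstruction theory. Its cone is a perfect obstruction theory relative to $\mathfrak B\times S$ with the same virtual class. By base change (\cite{BF}, Proposition 7.2), the class $\phi^![\M]^{\vir}$ is the virtual class of a second obstruction theory on $\M'$, with $K$-theory class $T^{\vir}_{\M'}+[\mathcal E]$.

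Siebert's formula (\cite{Sie}, Theorem 4.6) expresses a virtual class as the part of $c(T^{\vir})^{-1}\cap c_F$ in the virtual dimension. Here $c_F$ depends only on $\M'\to\mathfrak B$, and there are no terms of lower dimension. Its proof uses only the intrinsic normal cone and global resolutions, so it applies in this relative setting. Applying the formula to both obstruction theories gives the claim.
\end{proof}

\section{The plane model}\label{S:model}

\begin{con}\label{con:model}
Let $L,L_1,L_2\subset\PP^2_R$ be the coordinate lines and let $\Delta$ be their union. Fix $e>\max(w,1)$. Let $U$ be the moduli space of marked curves $(C,Z)$ together with an unramified map $\nu:C\to\PP^2$ such that
\begin{enumerate}
\item $\nu$ is birational onto a curve of degree $e$ avoiding the corners of $\Delta$;
\item $\nu^{-1}(\Delta)$ is the disjoint union of $Z$ and a reduced scheme $\xi$, and $\nu$ embeds it;
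\item if $w>0$, then $\nu(Z)$ is the divisor $wQ$ of $L$ for a point $Q\in L$.
\end{enumerate}
This is an algebraic space over $R$ \cite{HR}. Whenever a scheme is needed we pass to an affine \'etale chart. The map $U\to|\OO(e)|$ has finite fibers, since an unramified partial normalization is determined by a partition of the branches at each singular point. Put
\[ s=3e-w+1\quad(w>0),\qquad s=3e\quad(w=0). \]
For a $p$-acyclic curve this is the number of points of $\tilde C$ over $\Delta$.

Deformations of $\nu$ with fixed $Q$ are governed by $\omega_C\otimes\nu^*\OO(3)(-Z)$, which has no $H^1$. So $U$ is smooth over $R$ of relative dimension $a+s-1$. Let $V_h\subset U$ be the locus of simple curves with exactly $a-h$ nodes. By the same vanishing on $\tilde C$, it is smooth over $R$ of relative dimension $h+s-1$. The normalizations form a smooth family $\tilde{\mathcal C}\to V_h$.
\end{con}

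\subsection{A tropical dimension bound}

The next lemma follows the method of \cite{Tyo}.

\begin{lem}\label{lem:trop}
Let $\Theta\subset|\OO(e)|$ be a constructible set of integral curves over $k$. Suppose their normalizations have $p$-rank zero and at most $n$ points over $\Delta$. Then $\dim\Theta\leq n-1$.
\end{lem}

\begin{proof}
We may assume that $\Theta$ is a variety and that, after a finite base change, the normalizations form a smooth family. Then the hypotheses persist under field extension. Let $\mathbb K\supset k$ be a complete algebraically closed non-archimedean field with value group $\mathbb{R}$.

Suppose $\dim\Theta\geq n$. Then a member of $\Theta$ passes through $n$ general points of the plane. Tuples of points of the torus with prescribed valuations are Zariski dense. So we find a member $C$ over $\mathbb K$ through $n$ points whose valuations $v_1,\ldots,v_n\in\mathbb{R}^2$ have $2n$ coordinates that are linearly independent over $\QQ$.

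The semistable reduction of $\tilde C$ has $p$-rank zero. Hence the skeleton $\Gamma$ of $\tilde C$, punctured over $\Delta$, is a tree with at most $n$ unbounded legs. The valuation gives a balanced piecewise linear map $\Gamma\to\mathbb{R}^2$ with integral slopes whose image contains all $v_i$ (\cite{BPR}, Theorem 5.15). Choose a non-contracted edge or leg $E_i$ whose image contains $v_i$, and let $u_i\neq0$ be its slope. The $E_i$ are distinct, since $v_i-v_j$ has irrational direction.

Cut each $E_i$ at an interior point. This gives $n+1$ pieces, so one of them is bounded. The determinant of position and slope is constant along each edge. By balancing, its sum over the outgoing edges at any vertex is zero. Summing over the vertices of the bounded piece gives
\[ \sum_{i\in I}\pm\det(v_i,u_i)=0 \]
for a non-empty set $I$. This contradicts the choice of the $v_i$.
\end{proof}

\begin{prop}\label{prop:dim}
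We have $\dim U^{\ac}\leq s-1$. The non-simple curves in $U^{\ac}$ form a set of dimension at most $s-2$.
\end{prop}

\begin{proof}
It suffices to bound the images in $|\OO(e)|$. The first claim is Lemma \ref{lem:trop}. For the second we use the group $\mathrm{Aff}_2$ of automorphisms of $\PP^2$ preserving $L$. All translates of our curves have $p$-rank zero and $s-2e$ branches along $L$.

First suppose that $C$ is singular at $Z$. Translate $Q$ to the corner $L\cap L_1$. The branch at $Q$ absorbs at least two of the $e$ intersections with $L_1$. So there are at most $s-2$ points over $\Delta$, and by Lemma \ref{lem:trop} these translates form a set of dimension at most $s-3$. Letting $Q$ move adds one dimension.

Otherwise $C'=\nu(C)$ has a singular point $x\notin L$ that is not a node. Choose a line $\ell$ in its tangent cone and translate $(x,\ell)$ to $(L_1\cap L_2,L_1)$. If $C'$ has $r$ branches at $x$, the number of points over $\Delta$ is at most $s-\delta$, where
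\[ \delta=(C'\cdot L_1)_x+(C'\cdot L_2)_x-r. \]
For a point of multiplicity $m\geq3$ we have $\delta\geq(m+1)+m-m\geq4$. For a double point with one branch we have $\delta\geq3+2-1=4$. For two tangent smooth branches we have $\delta\geq4+2-2=4$. So these translates form a set of dimension at most $s-5$. The group $\mathrm{Aff}_2$ is transitive on the three-dimensional space of flags $(x,\ell)$, which gives the bound $s-2$.
\end{proof}

\subsection{The cycles of $p$-acyclic curves}

\begin{defi}\label{defi:cycles}
For $0\leq h\leq a$ let $H_h=R^1\pi_*\OO_{\tilde{\mathcal C}}$ on $V_{h,k}$. Define $\mathsf Z_h$ to be the closure in $U_k$ of the cycle $\Pi_h\lambda^{\loc}(H_h)\cap[V_{h,k}]$.
\end{defi}

By Proposition \ref{prop:dim} and Lemma \ref{lem:loc}, this is an effective integral cycle of codimension $a$. It is supported on $U^{\ac}$, on curves of geometric genus at most $h$.

\begin{lem}\label{lem:positive}
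Every point of $U^{\ac}$ with $g(\tilde C)=h$ lies in the support of $\mathsf Z_h$.
\end{lem}

\begin{proof}
Consider maps of degree $e$ from smooth curves of genus $h$ to $\PP^2_k$, with a marked point of contact order at least $w$ with $L$ if $w>0$. Every component of their moduli space has dimension at least $h+s-1$. So every component of its $p$-rank zero locus through $\tilde C\to\PP^2$ has dimension at least $s-1$. By Lemma \ref{lem:div}, applied along $L$ near $Z$, an \'etale neighborhood of this point maps to $U$ with finite fibers. By Proposition \ref{prop:dim}, the general curve in the image of such a component is simple. It lies in $V_h$, and the claim follows.
\end{proof}

\section{The localized virtual class of the model}\label{S:formula}

Let $T$ be the smooth space of possible $\xi$. It parametrizes $e-w$ distinct points of $L$ and $e$ distinct points on each of $L_1$ and $L_2$, away from the corners. Let $Y\to T$ be the family of blow ups of $\PP^2$ at $\xi$, and let $G\subset Y$ be the strict transform of $L$.

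A point of $U$ lifts to an unramified map $C\to Y_\xi$ that pulls back $G$ to $Z$ and avoids the strict transforms of $L_1$ and $L_2$. In particular
\begin{equation}\label{eq:det}
\det T_{Y/T}(-\log G)\ \text{ is trivial on }\mathcal C.
\end{equation}
Conversely, every deformation of this map to a fiber of $Y\to T$ that meets $G$ in a divisor $wQ$ comes from $U$. So by Lemma \ref{lem:div} the stack $\M_g(U)$ is \'etale over the stack of stable log maps to fibers of $(Y,G)\to T$. It inherits a virtual class of dimension $g+s-1$.

Define rational numbers $c_{g,h}$ for $g\geq h$ by
\begin{equation}\label{eq:c}
\sum_{g\geq h}(-1)^{g-h}c_{g,h}\hbar^{2g-2}=\gamma_w\,\sn_1^{2h-2}.
\end{equation}

\subsection{Contributions of simple curves}

Let $\mathscr U\subset\M_g(U)$ be the locus of maps over $V_h$ that factor through $\tilde{\mathcal C}$. It is open by Lemma \ref{lem:div} applied to $\tilde C\to Y_\xi$. The projection $\rho:\mathscr U\to V_{h,K}$ is proper.

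For a line bundle $N$ on $\tilde{\mathcal C}$, the cone of $R\pi_*N\to R\pi_*\mu^*N$ is $\mathcal E_N[-1]$, where $\mathcal E_N$ is a vector bundle of rank $g-h$ with fibers $H^0(R^1\mu_*\OO_\Sigma\otimes N)$. In particular there is an exact sequence
\begin{equation}\label{eq:seq}
0\to H^1(\tilde C,\OO)\to H^1(\Sigma,\OO)\to\mathcal E_\OO\to0 .
\end{equation}

\begin{lem}\label{lem:constant}
We have $\rho_*\big(c_{g-h}(\mathcal E_\OO^\vee)\cap[\mathscr U]^{\vir}\big)=c_{g,h}[V_{h,K}]$.
\end{lem}

\begin{proof}
For dimension reasons the left hand side is a locally constant multiple $c'_{g,h}$ of $[V_{h,K}]$. We may shrink $V_{h,K}$ and work over $\mathbb{C}$. Put $F=\sum_g(-1)^{g-h}c'_{g,h}\hbar^{2g-2}$.

\emph{Step 1: $w\leq1$.} Here $\mathscr U$ is the stack of degree one stable maps to the smooth curves $\tilde C$, relative to the point $Z$ if $w=1$. As such it has its own obstruction theory. The class $T^{\vir}$ coming from $Y$ is obtained from that one by subtracting $[\mathcal E_N]$, where $N$ is the normal bundle of $\tilde C\to Y_\xi$. By \eqref{eq:det} we have $\deg N=2h-2+w$. Lemma \ref{lem:vir} gives
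\[ (-1)^{g-h}c'_{g,h}=\int_{[\overline M_g(\tilde C/Z,1)]^{\vir}}e(\mathcal E_N)\,e(\mathcal E_\OO), \]
where we use that log and relative invariants agree \cite{AMW}. These are the degree one local invariants of $N\oplus\OO$. Their generating series with weights $\hbar^{2g-2h}$ is $(\sn_1/\hbar)^{\deg N}$, with or without a relative point (\cite{BP}, Theorem 7.1 and the gluing rule in degree one; see also \cite{Pan}). So $F=\gamma_w\sn_1^{2h-2}$.

\emph{Step 2: factorization for $w\geq2$.} The log normal bundle of $\tilde C\to(Y_\xi,G)$ has degree $2h-1$, hence no $H^1$. So we can fix $\xi$, and passing through $h$ general points of $\tilde C$ cuts out $\tilde C$ as a reduced point of its family. Thus $c'_{g,h}$ is the contribution of the open and closed set of maps onto $\tilde C$ to the invariant of $(Y_\xi,G)$ with $h$ point insertions and $\lambda_{g-h}$. It is unchanged when the surface, the divisor and the immersed curve are deformed together.

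Let $Y'$ be obtained from $Y_\xi$ by contracting one exceptional curve over $L_1$. Choose \'etale coordinates $x,y$ at the contact point with $G=\{y=0\}$ and $C=\{y=x^w\}$. In $Y'\times\AAA^1_t$ blow up the origin with weights $(1,w,1)$ for $(x,y,t)$. Then, over an \'etale neighborhood of $t=0$, blow up the strict transform of the section $(x,y)=(t,t^w)$. The general fiber is a deformation of $(Y_\xi,G,\tilde C)$, in which one blown up point has moved along $\tilde C$.

The central fiber has two components. The first is a weighted blow up of $Y'$, and the second is a blow up of $\PP(1,w,1)$ at one point. The curve degenerates to $\tilde C\cup C_2$ with $C_2=\{y=x^w\}$. It crosses the double curve transversally at a single point. It avoids the singular point of the total space and the point where the limit of $G$ meets the double curve. So in a neighborhood of the curve we have a simple normal crossing degeneration relative to a smooth divisor.

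The log normal bundles of $\tilde C$ and $C_2$ have degrees $2h-1$ and $0$. Keeping the $h$ points on $\tilde C$, the broken curve is therefore again an isolated unobstructed solution. We apply the degeneration formula \cite{Li} to the corresponding open and closed part of the moduli space, which involves only this neighborhood. There is one gluing point, of contact order one, and the Hodge bundle is the sum of the Hodge bundles of the two sides. The first side is the case $w=1$ of Step 1. Hence
\begin{equation}\label{eq:factor}
F=\gamma_1\,\sn_1^{2h-2}\cdot\varphi_w(\hbar),
\end{equation}
where the contribution $\varphi_w$ of $C_2$ depends only on $w$.

\emph{Step 3: the factor $\varphi_w$.} Take the toric surface with rays $(1,0)$, $(-1,-w)$ and $(0,1)$, and blow up one point on each of the first two toric divisors. Consider the class meeting each exceptional curve once and having contact order $w$ with the third divisor. With suitable coordinates its curves of maximal tangency are the $w$ smooth rational curves $y=(x-\zeta)^w$, $\zeta^w=1$. A stable log map with a component along the boundary would cover the whole boundary cycle, as in \cite{GPS}, Proposition 4.2. This is impossible for a class of arithmetic genus zero.

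By the quantum tropical vertex (\cite{Bou2}, using the vertex formula of \cite{Bou1}), the invariants of this class are given by one vertex of multiplicity $w$ and two legs of weight one. That is, their generating series with weights $\hbar^{2g-1}$ is $\sn_w/\sn_1^2$. Step 2 applies to each of the $w$ curves, with $h=0$. So $w\gamma_1\varphi_w=\sn_w/\hbar$, and \eqref{eq:factor} becomes $F=\gamma_w\sn_1^{2h-2}$.
\end{proof}

\subsection{The formula for the model}

\begin{prop}\label{prop:model}
In $A_{s-1}(U^{\ac})$ we have
\[ \Lambda_g[\M_g(U)]^{\vir}=\sum_{h\leq\min(g,a)}\frac{c_{g,h}}{\Pi_h}\,\mathsf Z_h . \]
Moreover, a point of $V_{h,k}$ lies on no $\mathsf Z_{h'}$ with $h'\neq h$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:dim} the group $A_{s-1}(U^{\ac})$ is free on components whose general member is simple. So it suffices to work near a $p$-acyclic point $\eta$ of some $V_{h,k}$. Shrink $U$ so that $V_h$ is closed.

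The maps over $V_h$ that factor through $\tilde{\mathcal C}$ form a closed subset of $\W_g(U)$ by properness, and an open subset by Lemma \ref{lem:div}. Every map over $\eta$ whose domain has $p$-rank zero belongs to this subset, because its dual graph is a tree. After shrinking $U$, the subset therefore contains all of $\W_g(U)_k^{\nil}$. Doing this for all genera up to $a$, we get $U^{\ac}\subset V_h$ near $\eta$. This proves the last claim. It also shows that the left hand side vanishes near $\eta$ if $g<h$.

For $g\geq h$, the sequence \eqref{eq:seq} is defined over $R$ and is compatible with Frobenius over $k$. By Lemma \ref{lem:loc} the left hand side equals
\[ \lambda^{\loc}(H_h)\cap\mathrm{sp}\ \rho_*\big(c_{g-h}(\mathcal E_\OO^\vee)\cap[\mathscr U]^{\vir}\big), \]
where $\mathrm{sp}$ denotes specialization. By Lemma \ref{lem:constant} and smoothness of $V_h$ over $R$, this is $c_{g,h}\lambda^{\loc}(H_h)\cap[V_{h,k}]$.
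\end{proof}

\section{Proof of the main theorems}\label{S:proof}

We return to the primitive and ordinary data $(X,D,\beta,P)$ of the introduction. Replace $B$ by its open subscheme of integral curves, which contains $B_k$. It carries a family of marked curves with $Z=wP$.

\subsection{Finiteness}

\begin{lem}\label{lem:D}
A map to $X_k$ from a nodal curve of $p$-rank zero has no component dominating $D_k$.
\end{lem}

\begin{proof}
Otherwise the ordinary elliptic curve $D_k$ would be an isogeny factor of the Jacobian of that component.
\end{proof}

\begin{prop}\label{prop:finite}
The set $B^{\ac}$ is finite.
\end{prop}

\begin{proof}
It is closed by Lemma \ref{lem:closed}. Suppose that it contains a curve.

In the rational case $B_k$ is an affine space, and the hyperplane at infinity in its closure $\bar B_k\subset|\beta|$ consists of divisors containing $D_k$. Our curve has a limit point there. Stable reduction of the normalizations at this point gives a map contradicting Lemma \ref{lem:D}.

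In the K3 case, a finite base change and resolution of singularities give a smooth projective surface $X'$ with a surjection $X'\to X_k$ and a fibration $\pi:X'\to\Gamma$ over a smooth curve, whose general fiber is smooth of $p$-rank zero. Curves have no \'etale cohomology with $\FF_p$-coefficients in degree two. So $H^2(\Gamma,\FF_p)=0$, and by proper base change $R^2\pi_*\FF_p=0$ and $R^1\pi_*\FF_p$ has finite support. The Leray spectral sequence gives $H^2(X',\FF_p)=0$, hence $H^2(X',\QQ_p)=0$.

The dimension of $H^2(-,\QQ_p)$ is the multiplicity of the slope zero in crystalline cohomology (\cite{Ill}, II.5). For the ordinary K3 surface $X_k$ it is one. But pullback to $X'$ is injective on rational crystalline cohomology. This is a contradiction.
\end{proof}

\subsection{Multiplicities}

\begin{con}\label{con:phi}
Fix a curve $C$ in $B^{\ac}$. Let $\mathcal A$ be a sufficiently ample line bundle on $X$. Choose sections $y_0$ of $\mathcal A(-D)\subset\mathcal A$ and $y_1,y_2$ of $\mathcal A$ whose reductions to $k$ are general. They define a rational map $X\dashrightarrow\PP^2$ that is regular along $C$ and sends $D$ to $L=\{y_0=0\}$.

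This map is \'etale at $P$ and at the singular points of $C$. It is an immersion on the smooth locus of $C$ and birational on $C$. By Bertini's theorem, $C$ meets the preimage of $\Delta$ transversally away from $P$, in points with distinct images. So the conditions of Construction \ref{con:model} hold for $C$, and hence for nearby curves. Replacing $B$ by an \'etale neighborhood of $C$, we obtain a morphism
\[ \phi:B\to U \]
under which the family of marked curves is pulled back. We shrink $B$ so that $\phi^{-1}(U^{\ac})=B^{\ac}$ is the single point $C$.
\end{con}

\begin{defi}\label{defi:mult}
The multiplicity $m_h(C)$ is defined by $\phi^!\mathsf Z_h=m_h(C)\cdot[C]$.
\end{defi}

Since $\dim B_k=a$ is the codimension of $\mathsf Z_h$, this is a proper intersection. By \cite{Ful}, Proposition 7.1, the number $m_h(C)$ is a non-negative integer, and it is positive exactly when $\phi(C)$ lies on $\mathsf Z_h$. So the assertions about $m_h(C)$ in Theorem \ref{thm:main} follow from Definition \ref{defi:cycles}, Lemma \ref{lem:positive} and the last claim of Proposition \ref{prop:model}.

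If $C$ is simple of geometric genus $h$, then $\phi^{-1}(V_{h,k})$ has tangent space $H^0(\tilde C,\omega_{\tilde C})\subset H^0(C,\omega_C)$. So it is smooth of dimension $h$, and $m_h(C)$ has the description given in the introduction.

\subsection{The contribution of one curve}

By Lemma \ref{lem:div} the stack $\M_g(B)$ is \'etale over $\M_g$. Indeed, an infinitesimal deformation of a log map factors through a curve in $|\beta|$ meeting $D$ in $wQ$, for a deformation $Q$ of $P$. Then $wQ\sim wP$, which forces $Q=P$ in characteristic zero. We give $\M_g(B)$ the virtual class pulled back from $\M_g$.

\begin{prop}\label{prop:local}
For every $C$ in $B^{\ac}$, the coefficient of $[C]$ in $\Lambda_g[\M_g(B)]^{\vir}$ is
\[ \sum_{h\leq\min(g,a)}\frac{c_{g,h}}{\Pi_h}\,m_h(C). \]
In particular $m_h(C)$ does not depend on the choice of $\phi$.
\end{prop}

\begin{proof}
We have $\M_g(B)=\M_g(U)\times_UB$, compatibly with the maps to $\mathfrak B$. The family $\mathcal C\to B$ carries two vector bundles of rank two, the pullbacks of $T_X(-\log D)$ and of $T_{Y/T}(-\log G)$. Both have trivial determinant, by $K_X+D=0$ and by \eqref{eq:det}.

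Let $\mathcal T$ be either of them. For $n\gg0$ the bundle $\mathcal T(n)|_C$ has no $H^1$ and has a nowhere vanishing section, since its rank exceeds $\dim C$. The section extends over a neighborhood of $C$ in $B$. So after shrinking $B$,
\[ [\mathcal T]=[\OO(-n)]+[\OO(n)]\quad\text{in }K^0(\mathcal C) \]
for both bundles, with the same $n$. We may also assume that the tangent bundles of $B$, $U$ and $T$ are trivial. Then the two classes $T^{\vir}$ are $[R\pi_*\mu^*\mathcal T]$ up to multiples of $[\OO]$. This includes the reduced theory of a K3 surface, which removes a trivial obstruction bundle \cite{MPT}.

The virtual dimensions are $g$ and $g+s-1$, and $\dim U-\dim B=s-1$. So Lemma \ref{lem:vir} applies with $\mathcal E=0$ and gives
\[ [\M_g(B)]^{\vir}=\phi^![\M_g(U)]^{\vir}. \]
Since $\Lambda_g$ commutes with $\phi^!$, the formula follows from Proposition \ref{prop:model}. As $c_{h,h}=1$, the formulas for $g=0,\ldots,a$ determine the $m_h(C)$.
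\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Push $[\M_g]^{\vir}$ forward to the stack of unmarked stable maps to $X$. This stack is proper over $R$ with finite diagonal \cite{AO}, so it has a finite cover by a proper $R$-scheme \cite{EHKV}. We may lift the cycle to this cover and compute $\int\lambda_g$ after specialization to $k$. By Lemma \ref{lem:loc}, (1), we may then replace $\lambda_g$ by $\lambda^{\loc}$.

The image divisor of a map in $\M_g$ either contains $D$ or meets it in $wP$. The same then holds on the support of the specialized cycle. By Lemma \ref{lem:D}, the maps with domain of $p$-rank zero have image in $B_k$. By primitivity they have degree one onto an integral curve. So near them the calculation is that of Construction \ref{con:Lambda}, and Proposition \ref{prop:local} gives
\[ (-1)^gN^g=\sum_{C\in B^{\ac}}\sum_h\frac{c_{g,h}}{\Pi_h}m_h(C)=\sum_hc_{g,h}\,n_h . \]
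Together with \eqref{eq:c} this is the claimed formula. Finiteness is Proposition \ref{prop:finite}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Lift $E$ to a smooth cubic over $R$. Multiplication by $3d$ is finite and flat, so after a finite extension of $R$ the point $P$ lifts with $\OO_E(3dP)\simeq\OO_E(d)$. A curve of degree $d'$ meeting $E_k$ only at $P$ has $d\mid d'$. So the data are primitive, and $\OO_E(3P)\otimes\OO(-1)$ has order $d$ over $K$ as well.

For such a point, Bousseau's refined sheaves/Gromov-Witten correspondence \cite{Bou3}, which builds on \cite{Gra}, together with the $\chi$-independence theorem \cite{MS}, gives
\[ \sum_gN^g\hbar^{2g-1}=\frac{1}{3d\,\sn_1}\sum_jb_{2j}(M_d)\,q^{j-(d^2+1)/2},\qquad q=e^{i\hbar}. \]
Compare this with Theorem \ref{thm:main} for $w=3d$, using $z=-\sn_1^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K3}]
The pair $(X,\beta)$ lifts to some $R$ \cite{Del}. The class $\beta$ is indivisible, since all its curves are integral. By the Katz-Klemm-Vafa formula for primitive classes \cite{MPT}, the series $\sn_1^2\sum_gN^g\hbar^{2g-2}$ is the coefficient of $x^a$ in the stated product, with $q=e^{i\hbar}$. By Theorem \ref{thm:main} it is also $\sum_hn_hz^h$.
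\end{proof}

\section{Explicit calculations}\label{S:calc}

\subsection{$(\PP^2,E)$}

The Betti numbers of $M_d$ for $d\leq5$ can be found in \cite{CC}. Theorem \ref{thm:plane} gives the following values of $n_h$. The number of curves, with multiplicity, is $\Pi_hn_h$. The first column consists of Takahashi's numbers \cite{Tak}.

\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{|c|ccccccc|}\hline
$d$ & $n_0$ & $n_1$ & $n_2$ & $n_3$ & $n_4$ & $n_5$ & $n_6$\\ \hline
$1,2$ & 1 & & & & & &\\
$3$ & 3 & 1 & & & & &\\
$4$ & 16 & 17 & 7 & 1 & & &\\
$5$ & 113 & 259 & 290 & 186 & 68 & 13 & 1\\ \hline
\end{tabular}
\end{center}

The last entry in each row has a direct check. The Hodge bundle of the family of plane curves over $\bar B=\PP^a$ is $\OO(1)^{\oplus a}$, whose top Chern class has degree $1$.

For $d=3$ the space $\bar B$ is a pencil of cubics containing $E$, and the Hasse invariant has $p-1$ zeros on it. If $E$ is ordinary they all lie in $B_k$. If $E$ is supersingular, then $E$ is one of them and fewer than $p-1$ remain. So the ordinarity of $D$ cannot be dropped from Theorem \ref{thm:main}.

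\subsection{K3 surfaces}

For $a=2$ and $a=3$ the polynomials in Theorem \ref{thm:K3} are
\[ 324+54z+3z^2,\qquad 3200+800z+88z^2+4z^3 . \]
The top coefficient $a+1$ agrees with the fact that the Hodge bundle on $|\beta|$ is the tangent bundle of $\PP^a$. The linear coefficients agree with Deuring's formula. When the rational curves are nodal, each of them gives $a$ poles of the $j$-invariant on the family of genus one curves. So $j$ has degree $an_0$, and there are $(p-1)an_0/12$ supersingular members. This is $54(p-1)$ for $a=2$ and $800(p-1)$ for $a=3$.

\end{document}
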